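\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Ex{\mathbb{E}}
\def\Sol{\mathcal{S}}
\def\Orb{\mathcal{O}}
\def\Exc{\mathcal{E}}
\def\Iso{\mathcal{I}}
\def\th{\theta}
\def\si{\sigma}
\def\ga{\gamma}
\def\ze{\zeta}
\def\io{\iota}
\def\La{\Lambda}
\def\ve{\varepsilon}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\ord{\operatorname{ord}}
\def\sg{\operatorname{sg}}
\def\Br{\mathrm{Br}}
\def\saw#1{(\!(#1)\!)}
\title{\bf On Finite Orbits of Painlev\'e VI\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
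\maketitle

\begin{abstract}
For every prime $p$ larger than an absolute constant, we classify all orbits
of the monodromy group of Painlev\'e VI on its cubic surfaces over
$\overline{\F}_p$. An orbit either lifts to a finite orbit in characteristic
zero, or is determined by its field of definition and some explicit signs.
This gives strong approximation for the four-parameter family at all large
primes, and the McCullough--Wanderley conjecture for all finite fields of
large characteristic. The proof combines the Galois action on braid groups
with an entropy estimate for Stickelberger exponents.
\end{abstract}

\section{Introduction} \label{sec:intro}
Behind Schwarz's list of algebraic hypergeometric functions stands the list
of finite subgroups of $SL_2(\C)$. In 1901 L.E.~Dickson \cite{Di} gave its
counterpart over $\overline{\F}_p$. For $p>5$, an irreducible finite subgroup
either comes from characteristic zero or is projectively conjugate to
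$PSL_2(\F_q)$ or $PGL_2(\F_q)$. For the sixth Painlev\'e equation the role
of finite groups is played by finite orbits of a mapping class group on a
family of cubic surfaces. Iwasaki \cite{Iw1} found arithmetic constraints on
these orbits over $\C$, and Lisovyy and Tykhyy \cite{LT} classified them.
The purpose of this article is to establish the nonlinear version of
Dickson's list.

This question is usually called strong approximation. For the Markoff
surface over $\F_p$ it was raised by Baragar \cite{Ba}, and settled for large
$p$ by Bourgain, Gamburd and Sarnak \cite{BGS2} together with Chen \cite{C1}.
McCullough and Wanderley \cite{MW} conjectured the answer for a one-parameter
family over every $\F_q$. Over $\F_p$ their conjecture was proved by Martin
\cite{Ma} outside some congruence classes of primes, and by Chen \cite{C2}
and Kingsbury-Neuschotz \cite{KN} for all large $p$. The full Painlev\'e
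family was proposed in \cite{BGS1}, and \cite{KN} determines its orbits over
$\F_p$ for a set of primes of density one. Two things obstruct the passage to
a complete list. The lower bound for orbit sizes in \cite{C2} concerns only
the one-parameter family. Moreover, the estimate \cite{CZ} by which orbits
are enlarged gives nothing for multiplicative groups with more than $p$
elements, and such groups occur in extensions of $\F_p$.

Our main result (\S\ref{sec:list}) covers all four parameters, all large
primes and extensions of every degree. The proof has two new steps. First,
the inertia groups above $p$ in the absolute Galois group of $\Q$ act on the
cubic surface as fractional Dehn twists, whose orders are the denominators of
certain numbers with small digits in base $p$ (\S\ref{sec:galois}). Second,
an entropy argument shows that these denominators can stay small along an
orbit only if a power of Frobenius is responsible
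(\S\S\ref{sec:entropy}--\ref{sec:field}). The idea of controlling orbits
through a Hurwitz space at the various places above $p$ is due to Chen
\cite{C2}, who uses stable reduction. The final count (\S\ref{sec:large}) is
a version of the ``endgame'' of \cite{BGS2,KN}.

\section{Dynamics on Character Varieties} \label{sec:char}
Let $p\ge 11$ be a prime and $k=\overline{\F}_p$. For $\th\in k^4$ let
$\Sol(\th)\subset k^3$ be the zero set of
\[
f(x,\th)=x_1x_2x_3+x_1^2+x_2^2+x_3^2-\th_1x_1-\th_2x_2-\th_3x_3+\th_4 .
\]
For $\{i,j,l\}=\{1,2,3\}$, the involution $\si_i$ replaces $x_i$ by
$x_i'=\th_i-x_jx_l-x_i$. The words of even length in $\si_1,\si_2,\si_3$ form
a group $G(2)$. It is the pure mapping class group of the four-punctured
sphere, and over $\C$ its action is the nonlinear monodromy of Painlev\'e VI
\cite{Iw2,CL}. An \emph{orbit} will mean a $G(2)$-orbit. Over $k$ every orbit
$\Orb$ is finite. We write $x_i(\Orb)$ for its set of $i$-th coordinates.

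\begin{problem} \label{prob}
Determine all orbits in $\Sol(\th)$.
\end{problem}

On the Cayley cubic, $\th=(0,0,0,-4)$, we can write $x_i=-t_i-t_i^{-1}$ with
$t_1t_2t_3=1$. The action is monomial in the $t_i$, and Teichm\"uller
representatives lift every orbit to characteristic zero.
\emph{From now on we exclude the Cayley cubic.}

There are two evident invariants of an orbit. A \emph{form} of $\Sol(\th)$ is
a pair $(q,e)$, where $q>1$ is a power of $p$ and $e\in\{\pm1\}^3$, such that
\[
e_1e_2e_3=1,\qquad \th_i^q=e_i\th_i\quad(i=1,2,3),\qquad \th_4^q=\th_4 .
\]
Its set of points
\[
\Sol^{q,e}=\{\,x\in\Sol(\th)\,:\,x_i^q=e_ix_i\ \ (i=1,2,3)\,\}
\]
is preserved by the $\si_i$. The form is \emph{untwisted} if $e=(1,1,1)$, in
which case $\Sol^{q,e}$ is the set of $\F_q$-points. The \emph{type} of a
point is the form with the least $q$ that contains it. The vector $e$ is
unique unless two coordinates vanish on the whole orbit, which then has at
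most two points. If a point of type $(q,e)$ lies in $\Sol^{q',e'}$, then $q'$
is a power of $q$, because the powers of Frobenius that act on $(x,\th)$ by a
sign change form a group.

The second invariant comes from \cite{CLM,KN}. Call the direction $j$
\emph{degenerate} if a plane $x_j=2\eta$, $\eta=\pm1$, cuts $\Sol(\th)$ in a
double line. For $j=2$ this means
\begin{equation} \label{eqn:deg}
\th_1=\eta\th_3,\qquad \th_1^2=4(4-2\eta\th_2+\th_4).
\end{equation}
Only the Cayley cubic satisfies this for both values of $\eta$. Under
(\ref{eqn:deg}), evaluating $f$ at $x_2=2\eta$ shows that on $\Sol(\th)$
\[
(x_2-2\eta)(x_2'-2\eta)=(x_1+\eta x_3-\th_1/2)^2 .
\]
On an untwisted form, let $\chi$ be the quadratic character of $\F_q$. Put
$\sg_2(x)=\chi(x_2-2\eta)$ if $x_2\ne2\eta$, and $\sg_2(x)=\chi(x_2'-2\eta)$
otherwise. The identity shows that $\si_2$ preserves $\sg_2$. So do $\si_1$
and $\si_3$, since they fix the double line pointwise. Thus each degenerate
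direction $j$ gives an invariant $\sg_j$, which vanishes only at fixed
points. Let $\nu(\th)$ be the number of degenerate directions.

\section{A Nonlinear Dickson's List} \label{sec:list}
These invariants and the list of \cite{LT} solve Problem \ref{prob}.

\begin{theorem} \label{thm:main}
There is an absolute constant $p_0$ with the following property. Let $p>p_0$
and $\th\in k^4$, $\th\ne(0,0,0,-4)$. Then $\Sol(\th)$ has an invariant subset
$\Exc(\th)$ of fewer than $10^5$ points such that:
\begin{enumerate}
\item Every orbit in $\Exc(\th)$ is the bijective reduction of a finite orbit
on a surface $\Sol(\tilde\th)$ over $\overline{\Z}_p$.
\item Two points outside $\Exc(\th)$ lie in the same orbit if and only if
they have the same type and, when this type is untwisted, the same $\sg_j$
for each degenerate direction $j$.
\item For every form $(q,e)$, the number of orbits of type $(q,e)$ outside
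$\Exc(\th)$ is
\[
\begin{cases}
1 & \text{if the form is twisted or $\nu(\th)=0$},\\
2 & \text{if the form is untwisted and $\nu(\th)=1$},\\
4 & \text{if the form is untwisted and $\nu(\th)\ge2$}.
\end{cases}
\]
These orbits together have $q^2+O(q)$ points.
\end{enumerate}
\end{theorem}

All implied constants in this article are absolute. We record two
consequences.

\begin{corollary} \label{cor:sa}
Let $\th\in\Z^4$ have no degenerate direction over $\Q$, and let $\Orb$ be an
infinite orbit of integer points. For all but finitely many primes $p$, the
reduction of $\Orb$ is the set of all $\F_p$-points outside
$\Exc(\th\bmod p)$.
\end{corollary}

\begin{corollary} \label{cor:mw}
Let $q$ be any power of a prime $p>p_0$. Two generating pairs $(A,B)$ and
$(A',B')$ of $SL_2(\F_q)$ are Nielsen equivalent if and only if $[A',B']$ is
conjugate in $SL_2(\F_q)$ to $[A,B]^{\pm1}$.
\end{corollary}

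Corollary \ref{cor:mw} is the Classification Conjecture of \cite{MW} for these
fields. The proofs of all three statements are completed in
\S\ref{sec:large}.

\section{Conics on a Cubic Surface} \label{sec:conic}
We describe the direction $1$. The other directions are obtained by permuting
the indices of $x$ and $\th$. Put
\[
\Delta_1(c)=(c^2-4)(c^2-\th_1c+\th_4)+\th_2^2+\th_3^2-\th_2\th_3c .
\]
A value $c\in k$ is \emph{regular} if $c\neq\pm2$ and $\Delta_1(c)\ne0$. Write
such a value as $c=\ze+\ze^{-1}$. The section $x_1=c$ is then a smooth conic.
If $(y_0,z_0)$ is its center, it is parametrized by
\begin{equation} \label{eqn:conic}
x_2=y_0+s+s',\quad x_3=z_0-\ze^{-1}s-\ze s',\quad
ss'=\frac{\Delta_1(c)}{(c^2-4)^2}.
\end{equation}
The \emph{rotation} $x\mapsto t\cdot x$ by $t\in k^\times$ is
$(s,s')\mapsto(ts,t^{-1}s')$. The involution $\si_3$ exchanges $s$ and $s'$,
and the Dehn twist $\si_2\si_3$ is the rotation by $\ze^2$.

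\begin{lemma} \label{lem:square}
We have $\Delta_1\ne(c^2-4)^2$. If $\nu(\th)=0$, then $\Delta_1$ is not a
square in $k[c]$.
\end{lemma}
\begin{proof}
Note that $\Delta_1(\pm2)=(\th_2\mp\th_3)^2$. So $\Delta_1=(c^2-4)^2$ forces
$\th=(0,0,0,-4)$. If $\Delta_1=(c^2-4+l(c))^2$ with $\deg l\le1$, the same
values show that $l=\eta(\th_2-\th_3c/2)$ with $\eta=\pm1$, up to exchanging
the indices $2$ and $3$. Comparing coefficients gives (\ref{eqn:deg}).
\end{proof}

Let $\Iso$ be the set of isomorphisms $\io$ from $k^\times$ onto
$\Z_{(p)}/\Z\subset\R/\Z$. It is a torsor under the compact group
$\operatorname{Aut}(k^\times)$, and we give it the invariant probability
measure. Let $\mu$ and $\varphi$ be the M\"obius and Euler functions. Then
\begin{equation} \label{eqn:ram}
\Ex_\io\exp(2\pi\sqrt{-1}\,\io(a))=\mu(d)/\varphi(d),\qquad d=\ord a .
\end{equation}
Write the roots of $\Delta_1$ as $b_j+b_j^{-1}$ $(j=1,\dots,4)$, and put
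$r_j(\io)=2\cos2\pi\io(b_j)$. With $\saw{s}=s-\lfloor s\rfloor-\frac12$,
define a function on $\R/\Z$ by
\[
N_\io(s)=4\saw{2s}-\sum_{j=1}^4
\bigl\{\saw{s+\io(b_j)}+\saw{s-\io(b_j)}\bigr\}.
\]
Away from the ten points $0,\frac12,\pm\io(b_j)$ it is odd and locally
constant, with
\begin{equation} \label{eqn:count}
N_\io(s)=\#\{\,j:r_j(\io)>2\cos2\pi s\,\}-2\qquad(0<s<1/2).
\end{equation}
Thus its values lie in $\{0,\pm1,\pm2\}$, and it vanishes exactly when
$2\cos2\pi s$ lies between the middle two of the $r_j(\io)$.

For a regular value $c=\ze+\ze^{-1}$ the point $\io(\ze)$ is never one of these
ten points. Put
\[
X_i(\io,\ze)=N_{p^i\io}\bigl(p^i\io(\ze)\bigr)\quad(i\in\Z),\qquad
R(\io,\ze)=\sum_{i\ge1}X_i(\io,\ze)\,p^{-i}.
\]
If $\ze$ and the $b_j$ lie in $\F_{p^m}$, the sequence $X$ has period $m$ and
\begin{equation} \label{eqn:R}
R(\io,\ze)=\frac1{p^m-1}\sum_{j=0}^{m-1}X_{-j}(\io,\ze)\,p^j .
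\end{equation}
Let $K(c)$ be the least common multiple of the denominators of the numbers
$R(\io,\ze)$, $\io\in\Iso$. Call $c$ \emph{active} if it is regular and $X$ is
not identically zero. In that case $0<|R|\le2/(p-1)$ for some $\io$, so that
\begin{equation} \label{eqn:Klow}
K(c)\ge(p-1)/2 .
\end{equation}

\section{Exceptional Orbits} \label{sec:exc}
An orbit $\Orb$ is \emph{exceptional} if, for each $i$, the set $x_i(\Orb)$
contains no value that is active in the direction $i$. Let $\Exc(\th)$ be the
union of these orbits. Let $w(\io)$ be the distance between the middle two of
the $r_j(\io)$.

\begin{lemma} \label{lem:width}
We have $\Ex_\io w(\io)\le3+\sqrt3/2<3.87$.
\end{lemma}
\begin{proof}
If all roots of $\Delta_1$ are $\pm2$, three of them coincide by Lemma
\ref{lem:square}, and $w=0$. Otherwise $b_j^2\neq1$ for some $j$, and
(\ref{eqn:ram}) gives $\Ex\,r_j^2\le3$. Now use $2w\le\sum_j|r_j|$.
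\end{proof}

\begin{lemma} \label{lem:exc}
The set $\Exc(\th)$ has fewer than $10^5$ points, and assertion $(1)$ of
Theorem \ref{thm:main} holds.
\end{lemma}
\begin{proof}
We use Fekete's discriminant argument. Take $n$ regular values that are not
active. The corresponding numbers $2\cos2\pi\io(\ze)$ are distinct algebraic
integers in an interval of length $w(\io)$, and varying $\io$ conjugates them.
Write their Vandermonde determinant in the monic Chebyshev polynomials of
that interval. Hadamard's inequality bounds its absolute value by
$(w/4)^{n(n-1)/2}(4n)^{n/2}$. Its norm is a nonzero integer, so Jensen's
inequality and Lemma \ref{lem:width} give
\[
1\le4n\bigl((6+\sqrt3)/8\bigr)^{n-1}.
\]
Hence $n<200$. At most six values are not regular, and therefore
$|\Exc(\th)|\le2\cdot205^2<10^5$.

For the lifting we spread out, as in \cite{KN}. Fix a transitive action of
$G(2)$ on $\{1,\dots,d\}$ with $d<10^5$. The pairs consisting of $\th$ and an
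equivariant map $\{1,\dots,d\}\to\Sol(\th)$ form a scheme of finite type over
$\Z$. These finitely many schemes are flat away from finitely many primes.
At the other primes each $k$-point lifts to $\overline{\Z}_p$.
\end{proof}

\section{Galois Twists} \label{sec:galois}
The Dehn twist may have very small order on a conic. The next theorem
supplies further rotations.

\begin{theorem} \label{thm:twist}
Let $x$ be a point of an orbit $\Orb$ such that $c=x_1$ is regular. If
$t^{K(c)}=1$, then the $j$-th coordinate of $t\cdot x$ belongs to $x_j(\Orb)$
for $j=2,3$.
\end{theorem}

We need two known facts about
$\tau\in\operatorname{Gal}(\overline{\Q}/\Q)$. Let $\lambda$ be the value of
the cyclotomic character at $\tau$. Let $\widehat F_2=\langle X,Y\rangle$ be
the profinite fundamental group of $\mathbb P^1-\{0,1,\infty\}$ at the
tangential base point $\overrightarrow{01}$. Then $\tau$ acts on it by
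\[
\phi_\tau(X)=X^\lambda,\qquad \phi_\tau(Y)=F(X,Y)^{-1}Y^\lambda F(X,Y),
\]
where $F=F_\tau$ lies in the closed commutator subgroup.

\medskip\noindent
{\bf (A)} (Drinfeld \cite{Dr}, Ihara and Matsumoto \cite{IM}.) Let
$\beta_1,\beta_2,\beta_3$ be the standard generators of the braid group
$\Br_4$, and put $\ga=\beta_2\beta_1^2\beta_2$. There is an automorphism
$\Phi_\tau$ of the profinite completion $\widehat\Br_4$ with
\begin{align*}
\beta_1&\mapsto\beta_1^\lambda,&
\beta_2&\mapsto F(\beta_1^2,\beta_2^2)^{-1}\beta_2^\lambda F(\beta_1^2,\beta_2^2),\\
\ga&\mapsto\ga^\lambda,&
\beta_3&\mapsto F(\ga,\beta_3^2)^{-1}\beta_3^\lambda F(\ga,\beta_3^2).
\end{align*}

From now on $\tau$ lies in an inertia group above $p$. Then $a^\lambda=a$ for
$a\in k^\times$, and hence $\tr M^\lambda=\tr M$ for $M\in SL_2(k)$. Let
$a,b\in k^\times$ with $a,b,ab\ne1$. Let $z:\widehat F_2\to k$ be the cocycle
for the character $X\mapsto a$, $Y\mapsto b$ with $z(X)=0$ and $z(Y)=1$. Put
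\[
B_\tau(a,b)=z(\phi_\tau(Y)).
\]
This is a value of the beta function of Ihara and Anderson \cite{Ih,An}. It
is the scalar by which $\tau$ acts on the $(a,b)$-eigenline of
$\mathrm{Jac}[p]\otimes k$. Here $\mathrm{Jac}$ is the Jacobian of a Fermat
curve whose degree is prime to $p$ and divisible by the orders of $a$ and $b$.

\medskip\noindent
{\bf (B)} (Stickelberger, Weil \cite{We}; see also \cite[\S3.4]{Ra}.) For each
$\io\in\Iso$ there is an inertia group $I_\io$ above $p$ such that, for
$a,b\in\F_{p^m}$ as above and $\tau\in I_\io$,
\begin{gather*}
B_\tau(a,b)=\prod_{j=0}^{m-1}\omega(\tau)^{p^jh(p^{-j}\io;\,a,b)},\\
h(\io;a,b)=\saw{\io(a)}+\saw{\io(b)}-\saw{\io(ab)}+\tfrac12\in\{0,1\}.
\end{gather*}
Here $\omega:I_\io\to\F_{p^m}^\times$ is the fundamental tame character, which
is surjective. The function $h$ is the CM type of $\mathrm{Jac}$, and the
formula is the action of inertia on the $p$-torsion of a CM abelian variety.
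The place is a homomorphism $\overline\Z\to k$ that sends
$\exp(\pm2\pi\sqrt{-1}\,\io(a))$ to $a$ for all $a$. The sign depends only on
orientation conventions and plays no role.

\medskip
Put $u=\beta_2^2$ and $v=\beta_3^2$. The group $\Pi=\langle\ga,u,v\rangle$ is
the kernel of forgetting the third strand in the pure braid group $P_4$. It
is the fundamental group of a four-punctured sphere, with peripheral loops
\[
\ga_1=\ga u^{-1}=\beta_2\beta_1^2\beta_2^{-1},\quad \ga_2=u,\quad\ga_3=v,\quad
\ga_4=(\ga v)^{-1}.
\]
Conjugation by $P_4$ induces the pure mapping classes. Since
$P_4=\Pi\rtimes P_3$, the closure of $\Pi$ in $\widehat P_4$ is $\widehat\Pi$.
The element $\beta_1^2\ga$ is central in $\langle\beta_1,\beta_2\rangle$, so
$F(\beta_1^2,u)=F(\ga^{-1},u)$. Thus $\Phi_\tau$ acts on $\widehat\Pi$ by
\begin{equation} \label{eqn:Phi}
\ga\mapsto\ga^\lambda,\quad
u\mapsto F(\ga^{-1},u)^{-1}u^\lambda F(\ga^{-1},u),\quad
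v\mapsto F(\ga,v)^{-1}v^\lambda F(\ga,v).
\end{equation}
In other words, it acts as $\phi_\tau$ on each of the two pairs of pants
bounded by $\ga$. We evaluate this on matrices. The result is a form modulo
$p$ of Gauss's connection formula. An $\ell$-adic form is due to Furusho
\cite{Fu}.

\begin{lemma} \label{lem:pants}
Let $C=\diag(\ze,\ze^{-1})$ with $\ze^2\ne1$, and let $U\in SL_2(k)$. Let the
eigenvalues of $U$ and $CU$ be $\mu^{\pm1}$ and $\nu^{\pm1}$, and assume that
$\ze\ne\mu^{\pm1}\nu^{\pm1}$ for all choices of signs. Then
\[
F(C,U)^{-1}U^\lambda F(C,U)=gUg^{-1},\quad
g=\diag\bigl(B_\tau(\ze^2,\mu\nu/\ze),\,B_\tau(\ze^{-2},\ze\mu/\nu)\bigr).
\]
\end{lemma}
\begin{proof}
Let $\psi$ be the character of $\widehat\Pi$ with
\[
\psi(\ga)=w=\ze^{-2},\qquad\psi(u)=a=\mu\nu/\ze,\qquad\psi(v)=b=\ze\mu/\nu .
\]
Each class in $H^1(\widehat\Pi,\psi)$ contains one cocycle with $z(\ga)=0$. We
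take $(z(u),z(v))$ as coordinates. Automorphisms preserving $\psi$ act by
pullback, and the transposed matrices give a representation $r$ of the group
of such automorphisms. This group contains $\Phi_\tau$ and the conjugations by
$\widehat P_4$. Elements of $\widehat\Pi$ act by scalars. By (\ref{eqn:Phi}) we
have $r(\Phi_\tau)=g$.

Conjugation by $\beta_1^2$ fixes $\ga$ and $v$ and sends $u$ to
$\ga^{-1}u\ga$. Hence $r(\beta_1^2)=\diag(w^{-1},1)=\ze C$.

Next let $\alpha=\beta_3\beta_2^2\beta_3^{-1}$. The element
$u\alpha v=(\beta_2\beta_3)^3$ commutes with $u$ and $v$. It conjugates $\ga_1$
to $(uv)\ga_1(uv)^{-1}$, because $(uv)^{-1}u\alpha v=\beta_2\beta_3^2\beta_2^{-1}$
commutes with $\ga_1$. The pullback of $z$ therefore takes the value
$(1-bw)z(u)+(a-w)z(v)$ on $\ga$. After subtracting a coboundary we find the
matrix
\[
M=I-\frac1{w-1}\begin{pmatrix}a-1\\ b-1\end{pmatrix}
\begin{pmatrix}1-bw&a-w\end{pmatrix}.
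\]
Its eigenvalues are $1$ and $ab=\mu^2$, and
$\tr(\ze CM)=a/w+b=\ze\mu(\nu+\nu^{-1})$. So $\mu^{-1}\,{}^t\!M$ has the same
determinant and diagonal entries as $U$. Its other entries are nonzero by
hypothesis. After conjugating $U$ by a diagonal matrix, which does not affect
the assertion, we may assume that $r(\alpha)$ is a scalar multiple of $U$.

The closed normal subgroup of $\widehat P_4$ generated by $v$ lies in
$\widehat\Pi$ and is normalized by $\beta_3$. It contains $F(\ga,v)$ and
$\beta_3^{\lambda-1}$. Hence $\Phi_\tau(\beta_3)\in\widehat\Pi\beta_3$. As
$\beta_3$ commutes with $\beta_1$, it follows that $\Phi_\tau(\alpha)$ is
$\widehat\Pi$-conjugate to
$F(\beta_1^2,\alpha)^{-1}\alpha^\lambda F(\beta_1^2,\alpha)$. Apply $r$, and
use $r(\Phi_\tau(\alpha))=g\,r(\alpha)g^{-1}$. Scalars do not affect $F$ and
are fixed by $\lambda$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
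For $\rho:\Pi\to SL_2(k)$ let $a_i=\tr\rho(\ga_i)=\mu_i+\mu_i^{-1}$. Let
$x_j(\rho)=\tr\rho(\delta_j)$, where $\delta_1=\ga$, $\delta_2=uv$ and
$\delta_3=\ga_1v$. Fricke's identity says that $x(\rho)\in\Sol(\th)$ for
\begin{gather*}
\th_1=a_1a_2+a_3a_4,\qquad\th_2=a_2a_3+a_1a_4,\qquad\th_3=a_1a_3+a_2a_4,\\
\th_4=a_1a_2a_3a_4+a_1^2+a_2^2+a_3^2+a_4^2-4 .
\end{gather*}
The group $P_4$ acts on $x(\rho)$ through $G(2)$ \cite{Iw2,CL}. Both statements
are trace identities over $\Z$. For this $\th$,
\[
\Delta_1=(c^2-a_1a_2c+a_1^2+a_2^2-4)(c^2-a_3a_4c+a_3^2+a_4^2-4),
\]
so we may take
$(b_1,b_2,b_3,b_4)=(\mu_2\mu_1,\ \mu_2/\mu_1,\ \mu_3\mu_4,\ \mu_3/\mu_4)$.

Every $\th$ arises in this way. Indeed, the $b_j$ can be prescribed, and
$\Delta_1$ determines $\th$ up to exchanging $\th_2,\th_3$ and negating both.
These changes are effected by exchanging $a_1,a_2$ and negating both.

Now put $\rho(\ga)=C=\diag(\ze,\ze^{-1})$, and choose $U=\rho(u)$ and
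$V=\rho(v)$ so that the $a_i$ take the required values. This prescribes just
the diagonal entries of $U$ and $V$. Computing $\tr UV$ and $\tr CU^{-1}V$
gives (\ref{eqn:conic}) with $s=U_{21}V_{12}$ and $s'=U_{12}V_{21}$. So
conjugating $V$ by $\diag(t,1)$ is the rotation by $t$. In particular we can
arrange that $x(\rho)=x$.

Since $\rho$ has finite image, it extends to $\widehat\Pi$. By (\ref{eqn:Phi})
and Lemma \ref{lem:pants}, applied to $(C^{-1},U)$ and $(C,V)$, the
representation $\rho\circ\Phi_\tau$ has the same $C$ and the same $a_i$.
Moreover $x(\rho\circ\Phi_\tau)=J_\tau\cdot x$, where
\begin{equation} \label{eqn:J}
J_\tau=\frac{B_\tau(\ze^2,b_2/\ze)\,B_\tau(\ze^2,b_3/\ze)}
{B_\tau(\ze^{-2},\ze b_1)\,B_\tau(\ze^{-2},\ze b_4)} .
\end{equation}
For $\tau\in I_\io$, fact (B) and the oddness of $\saw{\cdot}$ give
$J_\tau=\prod_{j=0}^{m-1}\omega(\tau)^{p^jX_{-j}(\io,\ze)}$. By (\ref{eqn:R})
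these values form a group whose order is the denominator of $R(\io,\ze)$. So
every $t$ with $t^{K(c)}=1$ is a product of values $J_\tau$.

Finally consider the set
\[
V_j(\rho)=\{\,\tr\rho(g\delta_jg^{-1})\,:\,g\in\widehat P_4\,\}.
\]
It contains $x_j(\rho)$, and it lies in $x_j(\Orb)$ because $P_4$ is dense in
$\widehat P_4$. Each $\delta_j$ is conjugate to $\ga$ in $\Br_4$. Indeed
$\delta_3=\beta_1^{-1}\delta_2\beta_1$, and
$\beta_3\delta_2\beta_3^{-1}=\beta_3\beta_2^2\beta_3$ is the conjugate of $\ga$
by $\beta_1\beta_2\beta_3$. Since $\Phi_\tau$ acts trivially on
$\widehat\Br_4/\widehat P_4$, the element $\Phi_\tau(\delta_j)$ is
$\widehat P_4$-conjugate to $\delta_j^\lambda$. Hence
$V_j(\rho\circ\Phi_\tau)\subset V_j(\rho)$. Iterating this inclusion proves
the theorem.
\end{proof}

\begin{remark}
Formula (\ref{eqn:J}) is the Galois counterpart of the quotient of gamma
functions in Jimbo's asymptotic formula for Painlev\'e VI \cite{Ji}.
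\end{remark}

\section{Entropy of Digits} \label{sec:entropy}
In this section and the next we consider sequences of data with $p\to\infty$,
and $o(1)$ refers to the sequence. No bound is assumed on the degrees of the
finite fields involved.

If $\th\in\F_q^4$, then about $q$ values $c$ satisfy $K(c)\le q+1$, namely the
regular values in $\F_q$. The following theorem is an approximate converse.

\begin{theorem} \label{thm:entropy}
Fix a direction. Let $K\ge(p-1)/2$, and let $W\subset k^\times$ be a finite set
with $|W|\ge K^{1-o(1)}$. Suppose that $c=\ze+\ze^{-1}$ is regular and
$K(c)\le K$ for every $\ze\in W$. Then there are a power $q=K^{1+o(1)}$ of $p$
and integers $a,b$ prime to $p$, with $|a|,|b|=K^{o(1)}$, such that
$\ze^{a+bq}$ is constant on at least $K^{1-o(1)}$ elements of $W$.
\end{theorem}

\begin{proof}
Put $\La=\log_pK\ge1/2$. We choose $\io\in\Iso$ and $\ze\in W$ independently and
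uniformly, so that $(X_i)$ is a stationary random sequence. We shall see that
about $\La$ consecutive terms determine the sequence, and that these terms
are nearly independent. A comparison of entropies then gives the relation.

\medskip\noindent
{\it Step 1: a common denominator.}
Distinct fractions with denominators at most $K$ differ by at least $K^{-2}$.
So $R(\io,\ze)$ is determined by its first $\lceil2\La\rceil$ digits $X_i$, and
takes at most $5^{\lceil2\La\rceil}$ values.

Let $r=\lfloor\sqrt{\log p}\rfloor$ and choose $\io_1,\dots,\io_r$
independently. Let $D_j(\ze)\le K$ be the least common denominator of
$R(\io_1,\ze),\dots,R(\io_j,\ze)$, with $D_0=1$. For some $j<r$ we have
$\Ex\log(D_{j+1}/D_j)\le(\log K)/r$. Fix $\io_1,\dots,\io_j$ so that this still
holds. Then $D_j$ takes at most $M=5^{r\lceil2\La\rceil}=K^{o(1)}$ values on
$W$. Its level sets of size at least $|W|/2M$ cover half of $W$. On one of
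them, say $\{D_j=D\}$, the expectation is at most $2(\log K)/r$.
\emph{Replace $W$ by this level set.}

Put $\delta=r^{-1/2}$. Call $(\io,\ze)$ \emph{good} if the denominator of
$D\cdot R(\io,\ze)$ is at most $K^\delta$. By Markov's inequality this has
probability $1-o(1)$. Let $L$ be the largest integer with
$p^L\le16K^{1+4\delta}$. Then $L\ge1$ and $\La/2\le L\le(1+o(1))\La$. We claim:
\begin{quote}
$(*)$ If a signed sum $v$ of at most four good sequences $X(\io,\ze)$ vanishes
at $L$ consecutive indices, then $v=0$.
\end{quote}
Indeed, $\sum_{i\ge1}v_ip^{-i}$ has denominator at most $K^{1+4\delta}$, and the
same holds for every shift of the periodic sequence $v$. Shift so that
$v_1=\dots=v_L=0$. The sum then has absolute value at most
$8p^{-L}/(p-1)<K^{-1-4\delta}$, so it is zero. Since $|v_i|\le8<p-1$, all $v_i$
vanish.

\medskip\noindent
{\it Step 2: a criterion for independence.}
\emph{All Shannon entropies $H$ of random variables built from $X$ are
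conditional on $\io$.} Let $\pi_\io$ be the law of $N_\io(s)$ for $s$ uniform
in $\R/\Z$. Let $Z,Z'$ be independent with law $\pi_\io$. Let $H_1$ and $H_2$
be the averages over $\io$ of the entropies of $Z$ and of $Z-Z'$.

We always have $H(Z-Z')\ge H(Z)$. Equality means that $Z-Z'$ is independent of
$Z'$, which forces $Z$ to be constant. By Lemma \ref{lem:width},
$w(\io)\le3.9$ with probability at least $1/200$. For such $\io$, formula
(\ref{eqn:count}) shows that the symmetric law $\pi_\io$ has $\pi_\io(0)$ bounded
away from $1$. These laws lie in a fixed compact set containing no point
mass. Hence there is an absolute constant $c_0$ with
\begin{equation} \label{eqn:gap}
H_2-H_1\ge c_0>0 .
\end{equation}

For $S\subset[1,2L]$ write $X_S=(X_i)_{i\in S}$. Call $S$ \emph{free} if
$H(X_S)\ge|S|H_1-o(\La)$. Put $Q=\lfloor\log p\rfloor$, fix $\ve>0$, and put
$Y=K^\ve$. We claim that $S$ is free under the following condition.
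\begin{quote}
$(**)$ For every nonzero $h=\sum_{i\in S}c_ip^i$ with integers $|c_i|<Q$, and
every $1\le d\le Y$, all fibers of $\ze\mapsto\ze^{dh}$ on $W$ have at most
$|W|/Y^2$ elements.
\end{quote}
Under $(**)$, for independent $\ze,\ze'\in W$ the order of $(\ze/\ze')^h$ is at
most $Y$ with probability at most $1/Y$. By (\ref{eqn:ram}) and the bound
$\varphi(d)\ge\sqrt d$ for $d>6$,
\[
\Ex_\io\bigl|\Ex_\ze\exp(2\pi\sqrt{-1}\,h\io(\ze))\bigr|^2\le2Y^{-1/2}.
\]
Let $u_i\in\R/\Z$ be independent variables whose density is the Fej\'er kernel
of degree $Q-1$, and put $s_i=p^i\io(\ze)+u_i$. Let $g_\io$ be the density of
$(s_i)_{i\in S}$ given $\io$. A nonzero vector $(c_i)$ gives $h\ne0$, so
Parseval's formula yields
\[
\Ex_\io\|g_\io-1\|_2^2\le(2Q)^{2L}\cdot2Y^{-1/2}=K^{-\ve/2+o(1)}=o(1).
\]
Thus, given $\io$, the joint law of the $\tilde X_i=N_{p^i\io}(s_i)$ is on
average within $o(1)$ of $\prod_i\pi_{p^i\io}$ in total variation. Hence
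$H(\tilde X_S)=|S|H_1+o(\La)$.

The event $\tilde X_i\ne X_i$ requires that $\|u_i\|>Q^{-1/2}$, or that $s_i$
lies within $Q^{-1/2}$ of one of the ten possible jumps. It therefore has
probability $o(1)$, uniformly in $i$. By Fano's inequality
$H(\tilde X_S\mid X_S)=o(\La)$, which proves the claim.

Apply this with $\ve<1/4$ to $S=[1,l]$, where
$l=\min(L,\lceil(1-4\ve)\La\rceil)$. A fiber has at most
$|dh|/p\le2YQp^{l-1}\le2QK^{1-3\ve}$ elements, so $(**)$ holds. Since
$l\ge L-4\ve\La-o(\La)$ and $\ve$ is arbitrary, \emph{the interval $A=[1,L]$ is
free}. By stationarity we also see that, given $\io$, the law of each $X_i$ is
on average within $o(1)$ of $\pi_{p^i\io}$. In particular $H(X_i)=H_1+o(1)$.

\medskip\noindent
{\it Step 3: two short blocks are dependent.}
Fix a small $\ve>0$ and put $n=\lceil\ve L\rceil$. Let $I$ consist of the last
$n$ elements of $A$, and let $A'=[L+1,2L]$. We claim that, for large $p$,
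condition $(**)$ fails for $I\cup I'$ for some interval $I'\subset A'$ of length
$n$.

Suppose otherwise along a subsequence, so that all these sets $I\cup I'$ are
free. Whenever $S$ is disjoint from $I$ and $I\cup S$ is free,
\[
\sum_{j\in S}H(X_j\mid X_I)\ge H(X_S\mid X_I)\ge|S|H_1-o(\La).
\]
Use this for $S=A-I$, and for at most $1/\ve+1$ intervals $I'$ covering $A'$.
We obtain
\begin{equation} \label{eqn:mutual}
\sum_{j\in(A-I)\cup A'}\bigl\{H(X_j)-H(X_j\mid X_I)\bigr\}=o(\La).
\end{equation}

Let $\ze'$ be a conditionally independent copy of $\ze$ given $(\io,X_I)$. Put
$X'=X(\io,\ze')$ and $v=X-X'$, so that $v_I=0$. Since $A$ is free,
\begin{equation} \label{eqn:lower}
H(X_A,X'_A)=2H(X_A)-H(X_I)\ge(2L-n)H_1-o(\La).
\end{equation}
Both $(\io,\ze)$ and $(\io,\ze')$ are good with probability $1-o(1)$. On this
event $(*)$ shows that $v_A$ determines $v_{A'}$, and that
$(X_{A'},X'_{A'})$ determines $(X_A,X'_A)$. Fano's inequality and
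subadditivity give
\begin{align*}
H(X_A,X'_A)&\le H(v_A)+H(X_{A'},X'_{A'}\mid v_{A'})+o(\La)\\
&\le\sum_{j\in A-I}H(v_j)+\sum_{j\in A'}H(X_j,X'_j\mid v_j)+o(\La).
\end{align*}
By (\ref{eqn:mutual}) and Pinsker's inequality, the law of $X_j$ given
$(\io,X_I)$ is within $o(1)$ of $\pi_{p^j\io}$, on average over the
conditioning and over these $j$. So the law of $(X_j,X'_j)$ given $\io$ is on
average within $o(1)$ of the product of two copies of $\pi_{p^j\io}$. Entropy
is uniformly continuous on a fixed finite alphabet. Therefore
\[
H(X_A,X'_A)\le(L-n)H_2+L(2H_1-H_2)+o(\La).
\]
With (\ref{eqn:lower}) this gives $n(H_2-H_1)\le o(\La)$. As $n\ge\ve\La/2$, it
contradicts (\ref{eqn:gap}) and proves the claim.

\medskip\noindent
{\it Step 4: conclusion.}
Take an exponent $dh$ violating $(**)$ for $I\cup I'$. Dividing it by
$p^{\min I}$ does not change the fibers. The result is a nonzero integer
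$a+bp^m$, with $m=\min I'-\min I\le L$ and
$|a|,|b|\le2YQp^{n-1}\le K^{3\ve}$. It has a fiber with at least $K^{1-3\ve}$
elements.

Now let $\ve$ tend to zero slowly. The size of a fiber is at most the
prime-to-$p$ part of $|a+bp^m|$. Hence $ab\ne0$ and $p^m=K^{1+o(1)}$. Finally
divide by the $p$-part of $a$, and absorb the $p$-part of $b$ into the power
of $p$.
\end{proof}

\section{Fields of Definition} \label{sec:field}
An orbit $\Orb\subset\Sol^{q,e}$ is \emph{large} in the form $(q,e)$ if, for
some direction $i$, the set $x_i(\Orb)$ contains at least $q^{0.9}$ regular
values $\ze+\ze^{-1}$ with $\ord\ze^2\ge q^{0.9}$. Its type is then $(q,e)$,
since a smaller type would allow at most $\sqrt q$ values.

\begin{theorem} \label{thm:field}
If $p$ exceeds an absolute constant, every orbit that is not exceptional is
large in some form.
\end{theorem}
\begin{proof}
Suppose that there is a sequence of counterexamples $\Orb$ with $p\to\infty$.
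Let $K$ be the maximum of $K(c)$ over the regular coordinates of $\Orb$ in all
three directions. By (\ref{eqn:Klow}), $K\ge(p-1)/2$. We use ``many'' to mean
at least $K^{1-o(1)}$. By the maximality of $K$, Theorem \ref{thm:entropy}
applies to any set of many regular coordinates of $\Orb$ in one direction.

\medskip\noindent
{\it Step 1: long Dehn twists.}
Apply Theorem \ref{thm:twist} at a coordinate attaining the maximum. It shows
that $\Orb$ has at least $K/2$ coordinates in another direction, which we
label $1$. Theorem \ref{thm:entropy} gives $h=a+bq$ and many regular
$\ze+\ze^{-1}\in x_1(\Orb)$ with the same value of $\ze^h$.

For these $\ze$ put $g=\gcd(\ord\ze,h)$. Then $\ord\ze=g\cdot\ord\ze^h$. So the
$\ze$ with a given $g$ lie in one cyclic group, on which the $h$-th power map
has kernel of order $g$. There are thus at most $g$ of them. Since $h$ has
$K^{o(1)}$ divisors, many $\ze$ have $g\ge K^{1-o(1)}$. For each of these, the
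group
\[
T=\{\,t\in\langle\ze^2\rangle\,:\,t^{a+bq}=1\,\}
\]
has many elements. As $q=K^{1+o(1)}$, it remains only to show that $\Orb$ lies
in a form $(q,e)$.

\medskip\noindent
{\it Step 2: we have $|a|=|b|$.}
Choose one of these values $c=\ze+\ze^{-1}$, and a point $x\in\Orb$ with
$x_1=c$. By Lemma \ref{lem:square}, after discarding at most three values we
have $ss'\ne1$ in (\ref{eqn:conic}). Write $t\cdot x=(c,y(t),z(t))$, which lies
in $\Orb$ for $t\in T$. Consider the curve
\[
E:\quad y_0+st+s't^{-1}=\xi+\xi^{-1}
\]
in $(k^\times)^2$. It is irreducible, because $y(t)^2-4$ is a square only when
$y_0=0$ and $ss'=1$. At its four places at infinity the orders of $(t,\xi)$ are
$(\pm1,\pm1)$. Comparing coefficients shows that the translations preserving
$E$ form a subgroup of $\{\pm(1,1)\}$. Let $d$ be its order.

Apply Theorem \ref{thm:entropy} to the regular values among the $y(t)$,
$t\in T$. We get $a',b',q'$ and a constant $\xi_0$ such that many points of $E$
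satisfy
\[
t^{a+bq}=1,\qquad\xi^{a'+b'q'}=\xi_0 .
\]
Put $q_0=\min(q,q')$. A superscript $(q_0)$ will mean that all coefficients
are raised to the power $q_0$. The two irreducible curves
\[
\{(t^{-a},\,\xi_0\xi^{-a'}):(t,\xi)\in E\},\qquad
\{(t^{bq/q_0},\,\xi^{b'q'/q_0}):(t,\xi)\in E^{(q_0)}\}
\]
have degree $K^{o(1)}$ and many common points. By B\'ezout's theorem they
coincide. The ratio of the orders of the two coordinates at infinity gives
$|a/a'|=|bq/(b'q')|$. Since $p\nmid aa'bb'$, we get $q=q'$ and $|ab'|=|a'b|$.

Raise the first coordinate to the power $2a'$ and the second to the power
$2a$. Up to translation and inversion of coordinates, the resulting curve is
the image of $E$ under the $2|aa'|$-th power map of the torus. It is also the
image of $E^{(q)}$ under the $2|a'b|$-th power map. Both exponents are even and
prime to $p$, so both maps have degree $d$ onto this curve. The degree of its
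first coordinate is therefore $4|aa'|/d=4|a'b|/d$. Hence $|a|=|b|$ and
$|a'|=|b'|$.

\medskip\noindent
{\it Step 3: descent.}
We now have $a+bq=b(q-\ve)$ with $\ve=\pm1$. Replace $T$ by its subgroup where
$t^q=t^\ve$, which still has many elements, and repeat Step 2. The new
exponent for $\xi$ is $b'(q-\ve')$ with $\ve'=\pm1$. So there is a constant
$e_2$ such that many points of $E$ satisfy $t^q=t^\ve$ and
$\xi^q=e_2\xi^{\ve'}$. At these points, and hence on all of $E$,
\[
y^{(q)}(t^\ve)=e_2\xi^{\ve'}+e_2^{-1}\xi^{-\ve'} .
\]
If $e_2^2\ne1$, this and the equation of $E$ would express $\xi$ rationally in
$t$, contrary to irreducibility. So $e_2=\pm1$ and $y^{(q)}(t^\ve)=e_2y(t)$
identically. In the same way $z^{(q)}(t^\ve)=e_3z(t)$ with $e_3=\pm1$.

Thus the sign change $(e_2,e_3)$ carries the conic $x_1=c$ to its Frobenius
conjugate. Put $e_1=e_2e_3$ and compare the two equations:
\[
c^q=e_1c,\quad\th_2^q=e_2\th_2,\quad\th_3^q=e_3\th_3,\quad
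\th_4^q-\th_4=(e_1\th_1^q-\th_1)c .
\]
Among five choices of $c$, two give the same $e$. Hence $\th_1^q=e_1\th_1$ and
$\th_4^q=\th_4$, so that $(q,e)$ is a form. Taking $t=1$ shows that $x$, and
therefore $\Orb$, lies in $\Sol^{q,e}$.
\end{proof}

\section{Large Orbits} \label{sec:large}
Fix a form $(q,e)$ with $q$ large. The set $k_i=\{c\in k:c^q=e_ic\}$ has $q$
elements. For a regular $c\in k_1$ we have $\ze^q=e_1\ze^\ve$ with $\ve=\pm1$.
In the coordinates (\ref{eqn:conic}), the map $x\mapsto(e_ix_i^q)$ sends $s$ to
$e_2s^q$ if $\ve=1$, and to $e_2s'^q$ if $\ve=-1$. So the points of
$\Sol^{q,e}$ on the conic form a torsor under the cyclic group
\[
T_c=\{\,t:t^{q-\ve}=1\,\},
\]
the group of rational points of a torus over $\F_q$. In particular
$|\Sol^{q,e}|=q^2+O(q)$.

\begin{lemma} \label{lem:cover}
Let $\Orb$ be large with respect to the direction $i$, and let $j\ne i$. Put
$d=2$ if $j$ is degenerate and $d=1$ otherwise. Then
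\[
|x_j(\Orb)|\ge q/d-O(q^{0.7}).
\]
\end{lemma}
\begin{proof}
Take $(i,j)=(1,2)$, and let $V$ be the set of values in the definition of a
large orbit. For $c\in V$ choose a point of $\Orb$ on the conic $x_1=c$, and
let $y_c(t)$ be the second coordinate of its rotation by $t$. Put
\[
n_c(y)=[T_c:\langle\ze^2\rangle]\cdot\#\{\,t\in\langle\ze^2\rangle:y_c(t)=y\,\}.
\]
This function is supported on $x_2(\Orb)$, has sum $q\pm1$, and is
$O(q^{0.1})$. We have
\[
\sum_yn_c(y)n_{c'}(y)=\sum_{\psi,\psi'}\ \sum_{y_c(t)=y_{c'}(t')}\psi(t)\psi'(t'),
\]
where $(t,t')\in T_c\times T_{c'}$, and $(\psi,\psi')$ runs over the
$O(q^{0.2})$ pairs of characters trivial on $\ze^2$ and $\ze'^2$.

Let $D(x_1,x_2)$ be the discriminant of $f$ with respect to $x_3$. The double
cover $y_c$ is branched over the two distinct roots of $D(c,\cdot)$. For a
given $y$, the polynomial $D(\cdot,y)$ has at most two roots unless the section
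$x_2=y$ is a double line. That requires $y=\pm2$ and occurs for at most one
$y$. So for each $c$ and all but $O(1)$ values $c'$, the two branch sets are
different, and they are disjoint if $d=1$. The curve $y_c(t)=y_{c'}(t')$ is
then absolutely irreducible of genus at most one, and of genus one if $d=1$.

By Weil's bound the inner sum is $O(\sqrt q)$, unless the Kummer sheaf of
$(\psi,\psi')$ is geometrically trivial on the normalization of this curve.
The orders of $(t,t')$ at its four places at infinity are $(\pm1,\pm1)$. So
triviality requires that $\psi$ and $\psi'$ are both trivial or both
quadratic. In the second case $tt'$ is the square of a function of degree
one, which is impossible in genus one. Thus
$\sum_y n_cn_{c'}\le dq+O(q^{0.7})$.

For the $O(|V|)$ remaining pairs the sum is $O(q^{1.1})$. The Cauchy--Schwarz
inequality for $\sum_{c\in V}n_c$ now gives the lemma.
\end{proof}

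\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertion (1) is Lemma \ref{lem:exc}. By Theorem \ref{thm:field}, each orbit
outside $\Exc(\th)$ is large in its type. We first bound the number of these
orbits of type $(q,e)$. Recall that $\varphi(n)=n^{1-o(1)}$.

\medskip\noindent
{\it Twisted forms.}
Two directions have $e_j=-1$. Neither is degenerate, because
$x\mapsto(e_ix_i^q)$ exchanges the planes $x_j=\pm2$. In these directions
$k_j$ contains $q^{1-o(1)}$ regular values with $\ord\ze=2(q-1)$. For them
$\ze^2$ generates $T_c$, so the points of the form on the conic lie in one
orbit. Lemma \ref{lem:cover} applies to one of these two directions. The orbit
is then large with respect to that direction, so the lemma applies to the
other as well. Hence any two large orbits meet a common conic of this kind,
and they coincide.

\medskip\noindent
{\it Untwisted forms.}
Call a regular $c\in\F_q$ \emph{primitive} if $\ze^2$ generates $T_c^2$. The
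$\F_q$-points of its conic then form two cycles of the Dehn twist. For a
generator $t$ of the group of $(q\mp1)$-th roots of unity one has
$\chi(t+t^{-1}-2)=\mp1$. Taking $\ze=\eta t$, we see that each sign of
$\chi(c-2\eta)$ occurs for $q^{1-o(1)}$ primitive values.

Call $c\in\F_q$ \emph{admissible} for $\Orb$ in the direction $j$ if $j$ is not
degenerate, or if $\chi(c-2\eta)\in\{0,\sg_j(\Orb)\}$. All elements of
$x_j(\Orb)$ are admissible. By Lemma \ref{lem:cover}, in two directions
$x_j(\Orb)$ misses only $O(q^{0.7})$ admissible values. It then contains more
than $q^{0.9}$ primitive values, so the same conclusion follows in the third
direction.

If some direction is not degenerate, any three large orbits share a primitive
value in that direction, so there are at most two. Otherwise the same
argument gives at most two for each value of $\sg_1$, and at most four in all.

Suppose that $\nu(\th)=0$. Then $\Delta_1$ is not a square, and each sign of
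$\chi(\Delta_1(c))$ occurs for $q^{1-o(1)}$ primitive values. Indeed, if
$\Delta_1$ has a root of odd multiplicity other than $\pm2$, Weil's bound gives
$\sum_\ze\psi(\ze)\chi(\Delta_1(\ze+\ze^{-1}))=O(\sqrt q)$ for every character
$\psi$ of $\F_q^\times$. M\"obius inversion then gives the assertion for
generators $\ze$. Otherwise $\Delta_1$ is $c^2-4$ times a square, and the two
signs come from $\ord\ze=q-1$ and $\ord\ze=q+1$.

So two large orbits $\Orb,\Orb'$ share primitive values $c_\pm$ with
$\chi(\Delta_1(c_\pm))=\pm1$. The involution $\si_3$ moves a point of a conic
by the rotation $s'/s$. We have $(s'/s)^{|T_c|/2}=\chi(ss')=\chi(\Delta_1(c))$,
both when $s\in\F_q$ and when $s'=s^q$. Hence $\si_3$ preserves the two cycles
over $c_+$ and exchanges those over $c_-$ (compare \cite{KN}). As $\si_3$
normalizes $G(2)$, the first fact gives $\si_3\Orb=\Orb$. The second then shows
that $\Orb$ contains both cycles over $c_-$. Therefore $\Orb=\Orb'$.

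\medskip\noindent
{\it Existence.}
The points of $\Sol^{q,e}$ that are exceptional or of smaller type number
$O(q)$, since a smaller type has $q'\le\sqrt q$. So the remaining points number
$q^2+O(q)$. On an untwisted form with a degenerate direction $i$, each value
of $\sg_i$ occurs on $q/2+O(1)$ conics $x_i=c$. If $j$ is another degenerate
direction, the function $x_j-2\eta$ has simple poles on these conics. By
Weil's bound each value of $\sg_j$ then occurs at $q/2+O(\sqrt q)$ points of
each conic. So the signs take at least two, respectively four, values on
orbits of type $(q,e)$ outside $\Exc(\th)$. These numbers equal the upper bounds
above, which proves (2) and (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sa}]
For large $p$ we have $\nu(\th\bmod p)=0$, and the reduction of $\Orb$ has more
than $10^5$ points. Apply Theorem \ref{thm:main} to the untwisted form with
$q=p$.
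\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mw}]
For a generating pair put $\kappa=\tr[A,B]+2$. Then $\kappa\ne4$, and
$x=-(\tr A,\tr B,\tr AB)$ lies on $\Sol(0,0,0,-\kappa)$. This surface has
$\nu=0$, and the $\si_i$ are induced by Nielsen moves.

The point $x$ is not exceptional. Otherwise, after enlarging $p_0$, the proof
of Lemma \ref{lem:exc} lifts its orbit within the family
$\th_1=\th_2=\th_3=0$. By \cite{DM,LT}, a finite orbit over $\C$ in this family,
other than on the Cayley cubic, consists of points with two zero coordinates
or comes from a binary tetrahedral, octahedral or icosahedral group. An
absolutely irreducible pair is determined up to conjugacy by its traces. So
$\langle A,B\rangle$ would normalize a torus or have order at most $120$, which
is false.

If $x$ had type $(q',e)$ with $q'<q$, the trace $t$ of every word in $A,B$
would satisfy $t^{q'}=\pm t$. This is impossible, since every element of
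$\F_q$ is such a trace. So by Theorem \ref{thm:main}, the points $x$ with a
given $\kappa$ form one orbit. This proves the $Q$-Classification Conjecture
of \cite{MW} for $\F_q$. Martin \cite[Theorem 1.5]{Ma} has shown, for every
prime power $q$, that it implies the stated classification of Nielsen classes.
\end{proof}

\section{Small Characteristics} \label{sec:small}
We have not computed $p_0$, and Problem \ref{prob} is not solved here for
$p\le p_0$. Theorem \ref{thm:twist} and the bound on $|\Exc(\th)|$ hold for all
$p\ge11$, and the count of large orbits needs only $q$ to be large. Apart
from the lifting in Lemma \ref{lem:exc}, the size of $p$ enters through
\S\ref{sec:entropy}, where the five digits $0,\pm1,\pm2$ must carry little
information compared with a digit in base $p$. A version of Theorem
\ref{thm:entropy} for fixed $p$ and $K\to\infty$ would allow the arguments of
\S\S\ref{sec:field}--\ref{sec:large} to be carried out for the large fields of
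that characteristic.

\end{document}
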